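\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathbb D}
\newcommand{\hh}{\mathbb H}
\newcommand{\Sc}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathscr W}
\newcommand{\LL}{\mathscr L}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Bi-Sobolev extensions with optimal distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46E35, 30C62}
\keywords{Sobolev homeomorphisms, Beurling--Ahlfors extension, mappings of finite distortion, David maps}

\begin{abstract}
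We characterize the circle homeomorphisms that extend to the disk with distortion in $\LL^r$, for every $1\le r<\infty$, and those that extend with exponentially integrable distortion. Moreover, every circle homeomorphism has one extension which realizes all the Sobolev exponents and all of these distortion classes that its boundary values allow, both for the map and for its inverse. This strengthens the bi-Sobolev extension theorem of Koski and Onninen and its Orlicz version due to Zhu.
\end{abstract}

\maketitle

\section{Introduction}

Beurling and Ahlfors \cite{BA} identified the boundary values of quasiconformal self-maps of the unit disk $\dd$ with the quasisymmetric homeomorphisms of the unit circle $\Sc$. To fix notation, let $\varphi\colon\Sc\to\Sc$ be a homeomorphism; all homeomorphisms in this paper preserve orientation. Write $\varphi(e^{2\pi ix})=e^{2\pi if(x)}$ with an increasing homeomorphism $f$ of $\R$. Then $\varphi$ is \emph{quasisymmetric} if
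\[
\delta_\varphi(x,t)=\max\left\{\frac{f(x+t)-f(x)}{f(x)-f(x-t)},\ \frac{f(x)-f(x-t)}{f(x+t)-f(x)}\right\}
\]
is bounded on $[0,1]\times(0,\frac12]$. By an \emph{extension} of $\varphi$ we mean a homeomorphism $h$ of $\overline\dd$ onto itself that equals $\varphi$ on $\Sc$. It has \emph{finite distortion} if $h\in\W^{1,1}_{\rm loc}(\dd)$ and $|Dh|^2\le KJ_h$ almost everywhere for some finite measurable $K\ge1$. Here $|Dh|$ is the operator norm. The least such function is denoted by $K_h$, and the use of this symbol presupposes finite distortion. The map $h$ is \emph{quasiconformal} if $K_h\in\LL^\infty(\dd)$, and it is a \emph{David map} if $e^{\kappa K_h}\in\LL^1(\dd)$ for some $\kappa>0$.

The Sobolev regularity of extensions is well understood. By the trace theorem \cite{St}, if $\varphi$ has an extension in $\W^{1,p}(\dd)$, $1<p<\infty$, then it satisfies the \emph{$p$-Douglas condition}
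\begin{equation}\label{eq:douglas}
\int_\Sc\int_\Sc\Phi\left(\left|\frac{\varphi(\xi)-\varphi(\eta)}{\xi-\eta}\right|\right)|d\xi|\,|d\eta|<\infty
\end{equation}
with $\Phi(t)=t^p$. Koski and Onninen \cite[Theorem 1.5]{KO} proved that the $p$-Douglas condition for $\varphi$ and the $q$-Douglas condition for $\varphi^{-1}$ together yield an extension with $h\in\W^{1,p}$ and $h^{-1}\in\W^{1,q}$. Zhu \cite{Zh} carried their construction over to doubling $N$-functions $\Phi$.

Much less is known about the distortion. Astala, Iwaniec, Martin and Onninen \cite[Theorem 11.1]{AIMO} showed that an extension with $K_h\in\LL^1$ exists exactly when $\log|\varphi(\xi)-\varphi(\eta)|$ is integrable. That case is special, because $\int K_h$ is the Dirichlet energy of $h^{-1}$. For $1<r<\infty$, Karafyllia and Ntalampekos \cite{KN} proved that $\delta_\varphi\in\LL^r$ suffices for an extension with $K_h\in\LL^r$, and asked whether it is necessary. By \cite[Example 1.1]{KO}, not even $\log\delta_\varphi\in\LL^{r'}$ is necessary when $r'>r$. To my knowledge no characterization was known for any $1<r<\infty$. Our first result supplies one.

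\begin{theorem}\label{thm:Lr}
Let $1\le r<\infty$. For a homeomorphism $\varphi\colon\Sc\to\Sc$ the following are equivalent.
\begin{enumerate}[\rm(a)]
\item $\varphi$ has an extension $h$ with $K_h\in\LL^r(\dd)$.
\item $\varphi$ satisfies the \emph{$r$-logarithmic condition}
\begin{equation}\label{eq:log}
\int_\Sc\int_\Sc\big|\log|\varphi(\xi)-\varphi(\eta)|\big|^r\,|d\xi|\,|d\eta|<\infty .
\end{equation}
\item $\log\delta_\varphi\in\LL^r([0,1]\times(0,\frac12])$.
\end{enumerate}
\end{theorem}

The same problem for David maps comes from complex dynamics. The bound $\delta_\varphi=O(\log\frac1t)$ is sufficient \cite{CCH,Za}, and so is exponential integrability of $\delta_\varphi$ \cite{KN}. The known necessary condition is $\delta_\varphi=O(t^{-a})$ for some $a>0$ \cite{Za}. The gap is recorded as open in \cite{LOR}. In contrast with Theorem~\ref{thm:Lr}, no integrability condition on $\delta_\varphi$ can close it.

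\begin{example}\label{ex}
There are circle homeomorphisms $\varphi$ and $\psi$ such that $\varphi$ has a David extension, $\psi$ has none, and yet $|\{\delta_\psi\ge\lambda\}|\le|\{\delta_\varphi\ge\lambda\}|$ for all large $\lambda$.
\end{example}

What matters instead is how $\varphi$ matches the scales of the two circles. Identify $\Sc$ with $\R/\Z$, so that it has length $1$. Let $\D$ be the family of dyadic arcs $[j2^{-n},(j+1)2^{-n})$ with $n\ge4$ and $0\le j<2^n$. The \emph{core} of a closed arc $A$, $0<|A|<1$, is the unique $I\in\D$ that contains the midpoint of $A$ and satisfies $8|I|\le|A|<16|I|$. We call an ordered pair $I,J\in\D$ \emph{linked}, and write $I\sim J$, if for some arc $A$ the core of $A$ is $I$ and the core of $\varphi(A)$ is $J$.

\begin{theorem}\label{thm:david}
For a homeomorphism $\varphi\colon\Sc\to\Sc$ the following are equivalent.
\begin{enumerate}[\rm(a)]
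\item $\varphi$ has a David extension.
\item $\varphi$ satisfies the \emph{linking condition}: there is $C_\varphi<\infty$ such that
\begin{equation}\label{eq:link}
\sum_{I\in\D}\frac1{\log(1/|I|)}\Big(\sum_{J:\,I\sim J}b_J\Big)^2\le C_\varphi\sum_{J\in\D}b_J^2
\qquad\text{for all }b_J\ge0 .
\end{equation}
\item $\varphi$ has an extension with $K_h(z)\le C'_\varphi\log\frac e{1-|z|}$ almost everywhere.
\end{enumerate}
\end{theorem}

The linked pairs also determine the extremal dilatation up to an absolute factor.

\begin{theorem}\label{thm:qc}
Let $\|T_\varphi\|\in[1,\infty]$ be the norm on $\ell^2(\D)$ of the matrix with entry $1$ at the linked pairs and $0$ elsewhere. There is an absolute constant $C$ such that
\[
C^{-1}\|T_\varphi\|^2\le\inf\big\{\|K_h\|_\infty:\ h\text{ extends }\varphi,\ h(0)=0\big\}\le C\|T_\varphi\|^2 .
\]
\end{theorem}

The existence statements in Theorems~\ref{thm:Lr} and~\ref{thm:david} are special cases of our main result. It says that Sobolev regularity and integrability of the distortion, for the map and for its inverse, never compete.

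\begin{theorem}\label{thm:main}
Every homeomorphism $\varphi\colon\Sc\to\Sc$ has an extension $h$, locally bi-Lipschitz in $\dd$, such that for all $1<p<\infty$ and all $1\le r<\infty$ simultaneously:
\begin{enumerate}[\rm(i)]
\item $h\in\W^{1,p}(\dd)$ if and only if $\varphi$ satisfies the $p$-Douglas condition;
\item $K_h\in\LL^r(\dd)$ if and only if $\varphi$ satisfies the $r$-logarithmic condition;
\item $h$ is a David map if and only if $\varphi$ satisfies the linking condition;
\item $h$ is quasiconformal if and only if $\varphi$ is quasisymmetric;
\item $\int_\dd\Phi(c|Dh|)<\infty$ for every nondecreasing $\Phi\colon[0,\infty)\to[0,\infty)$ for which \eqref{eq:douglas} holds, where $c>0$ is an absolute constant.
\end{enumerate}
The same five statements hold for $h^{-1}$ and $\varphi^{-1}$. If the boundary condition in one of {\rm(i)--(iv)} fails, then no extension has the corresponding property.
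\end{theorem}

Part (i), applied to $h$ and $h^{-1}$, is the theorem of Koski and Onninen, and part (v) contains the existence half of Zhu's theorem. Their construction cannot give (ii)--(iv). In half-plane coordinates it preserves the height, which forces $K_h\ge|Dh|$, whereas a quasisymmetric map need not have a $\W^{1,r}$ extension for a given $r>2$. The Beurling--Ahlfors extension cannot give (ii) or (iii) either, since its distortion is at least $\delta_\varphi/4$ \cite{KN}.

The closure of a bounded simply connected Lipschitz domain is a bi-Lipschitz image of $\overline\dd$ \cite{Tu}, and the classes in (i) and (ii) are invariant under bi-Lipschitz changes of variables. Theorem~\ref{thm:main} therefore settles when variational problems that penalize both stretching and distortion have a competitor of finite energy.

\begin{corollary}
Let $\mathbb X,\mathbb Y$ be bounded simply connected Lipschitz domains in the plane, and let $\varphi\colon\partial\mathbb X\to\partial\mathbb Y$ be a homeomorphism. Let $1<p,q<\infty$ and $1\le r,r'<\infty$. Suppose that each of the four conditions
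\[
h\in\W^{1,p}(\mathbb X),\quad h^{-1}\in\W^{1,q}(\mathbb Y),\quad K_h\in\LL^r(\mathbb X),\quad K_{h^{-1}}\in\LL^{r'}(\mathbb Y)
\]
holds for some homeomorphism $h\colon\overline{\mathbb X}\to\overline{\mathbb Y}$ equal to $\varphi$ on $\partial\mathbb X$. Then all four hold for one such homeomorphism.
\end{corollary}

Our construction starts from the map $A\mapsto\varphi(A)$ on the half-plane of intervals, whose vertical average is the Beurling--Ahlfors extension. Instead of averaging, we correct this map once in the domain and once in the target, using weights attached to the linked pairs. The idea of treating the linked pairs as cells of a surface was suggested by Guirardel's core of a product of two trees \cite{Gu}; no result from there is used. The weights for David maps come from Gagliardo's converse of the Schur test \cite{Ga}. The necessity proofs rest on the classical length--area method, as does the necessary condition in \cite{Za}.

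\section{Preliminaries}

The letters $c,C$ denote positive absolute constants, and a subscript indicates a dependence. Let $\hh$ be the upper half-plane and $E(z)=e^{2\pi iz}$. We choose the lift $f$ with $0\le f(0)<1$, so that $f(x+1)=f(x)+1$ and $|f(x)-x|\le2$. An arc $I\in\D$ is also viewed as a subinterval of $[0,1)$, with midpoint $x_I$. We write $17I$ for the closed concentric arc of length $\min\{1,17|I|\}$.

The linked pairs of $\varphi^{-1}$ are those of $\varphi$ in reverse order, so every statement below has a counterpart for $\varphi^{-1}$. Put
\[
N(I)=\#\{J:I\sim J\},\qquad N^*(J)=\#\{I:I\sim J\}.
\]
An arc $A$ with core $I$ satisfies $I\subset A\subset17I$. Hence
\begin{equation}\label{eq:incl}
I\sim J\quad\Longrightarrow\quad\varphi(I)\subset17J\ \text{ and }\ J\subset\varphi(17I).
\end{equation}
In particular, \emph{a given $I$ is linked to at most $18$ arcs $J$ of each length}, and these lengths lie between $|\varphi(I)|/17$ and $|\varphi(17I)|$. As every $I$ is a core,
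\begin{equation}\label{eq:N}
1\le N(I)\le C\log\big(e/|\varphi(I)|\big).
\end{equation}

We first put the boundary conditions in dyadic form. For the Douglas condition this is standard, compare \cite{KO,Zh}.

\begin{lemma}\label{lem:douglas}
If $\Phi\ge0$ is nondecreasing and \eqref{eq:douglas} holds, then
\[
\sum_{I\in\D}|I|^2\,\Phi\left(\frac{|\varphi(17I)|}{30|I|}\right)<\infty .
\]
\end{lemma}

\begin{proof}
For all but finitely many $I$, the concentric arc of length $19|I|$ and its image are shorter than a half circle. For such $I$ let $I^-$ and $I^+$ be the arcs of length $|I|$ just before and just after $17I$. If $(\xi,\eta)\in I^-\times I^+$, then $|\varphi(\xi)-\varphi(\eta)|\ge4|\varphi(17I)|$ and $|\xi-\eta|\le38\pi|I|\le120|I|$. The sets $I^-\times I^+$ have disjoint interiors, and the claim follows.
\end{proof}

\begin{proposition}\label{prop:dyadic}
For $1\le r<\infty$, conditions {\rm(b)} and {\rm(c)} of Theorem~\ref{thm:Lr} are each equivalent to
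\[
S_r:=\sum_{I\in\D}|I|^2N(I)^r<\infty .
\]
\end{proposition}

\begin{proof}
Let $\ell(x,t)=-\log(f(x+t)-f(x))$ for $0<t\le1$. This function is nonnegative and $1$-periodic in $x$. We compare all three conditions with $\ell\in\LL^r((0,1)^2)$.

For $\xi=E(x)$ and $\eta=E(x+t)$, the quantity $\big|\log|\varphi(\xi)-\varphi(\eta)|\big|$ differs by a bounded amount from $\max\{\ell(x,t),\ell(x+t,1-t)\}$. This handles (b).

Since $\log\delta_\varphi(x,t)=|\ell(x,t)-\ell(x-t,t)|$, condition (c) follows from $\ell\in\LL^r$. Conversely,
\[
\ell(x,t)\le\ell(x,2t)+\log\big(2\delta_\varphi(x+t,t)\big),\qquad0<t\le\tfrac12 .
\]
The $\LL^r$ norm $\nu(\epsilon)$ of $\ell$ over $(0,1)\times(\epsilon,1)$ is finite and therefore satisfies
$\nu(\epsilon)\le\nu(\frac12)+2^{-1/r}\nu(\epsilon)+\|\log(2\delta_\varphi)\|_r$.
So (c) bounds $\nu(\epsilon)$ independently of $\epsilon$.

If $x$ lies in the left half of $I$ and $|I|/4<t\le|I|/2$, then $N(I)\le C(1+\ell(x,t))$ by \eqref{eq:N}. These rectangles are disjoint and have area $|I|^2/8$. Thus $\ell\in\LL^r$ implies $S_r<\infty$.

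Finally, let $A=E([x,x+t])$ have core $I$, and let the core of $\varphi(A)$ have length $2^{-n}$. Then $\ell(x,t)\le(n-3)\log2$. Enlarge $A$ continuously about its midpoint until it fills the circle. The cores of the enlarged arcs are $I=I^{(0)}$ and its dyadic ancestors $I^{(1)},I^{(2)},\dots$ in $\D$. The cores of their images take each of the $n-3$ lengths $2^{-n},\dots,2^{-4}$. Hence $\ell(x,t)\le\sum_dN(I^{(d)})$, where terms for nonexistent ancestors are zero. The pairs $(x,t)$ with a given core $I$ fill an area $8|I|^2$. By Minkowski's inequality,
\[
\|\ell\|_r\le\sum_{d\ge0}\Big(\sum_I8|I|^2N(I^{(d)})^r\Big)^{1/r}=\sum_{d\ge0}\big(8\cdot2^{-d}S_r\big)^{1/r}.\qedhere
\]
\end{proof}

A \emph{system of weights} is a pair of positive functions $\alpha,\beta$ on the set of linked pairs such that
\[
\sum_{J:\,I\sim J}\alpha(I,J)\le1\ \text{ for every }I,\qquad
\sum_{I:\,I\sim J}\beta(I,J)\le1\ \text{ for every }J.
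\]
An average of systems of weights is again one. A function $k\colon\D\to(0,\infty)$ is a \emph{majorant} for $\varphi$ if
\[
\sum_I\frac1{k(I)}\Big(\sum_{J:\,I\sim J}b_J\Big)^2\le\sum_Jb_J^2
\]
for all finitely supported $b\ge0$, and hence for all $b\ge0$. Thus \eqref{eq:link} says that $C_\varphi\log(1/|I|)$ is a majorant. When finite, $\|T_\varphi\|^2$ is the least constant majorant. The next lemma is the converse of the Schur test \cite{Ga} in the form we need.

\begin{lemma}\label{lem:schur}
If $k$ is a majorant, there is a system of weights with $\alpha(I,J)\beta(I,J)=1/(2k(I))$.
\end{lemma}

\begin{proof}
The operator $(Tb)_I=k(I)^{-1/2}\sum_{J:I\sim J}b_J$ has nonnegative entries and norm at most $1$ on $\ell^2(\D)$. Take a strictly positive $w\in\ell^2(\D)$ and put $b=\sum_{n\ge0}2^{-n}(T^*T)^nw$. Then $b>0$ and $T^*Tb\le2b$. With $a_I=\sum_{J:I\sim J}b_J$ this reads $\sum_{I:I\sim J}a_I/k(I)\le2b_J$. Take $\alpha(I,J)=b_J/a_I$ and $\beta(I,J)=a_I/(2k(I)b_J)$.
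\end{proof}

\section{The weighted extension}

In this section we turn any system of weights into an extension. As a guide, one may think of each linked pair as a rectangle of size $|I|\times\alpha|I|$ that is sent to a rectangle of size $\beta|J|\times|J|$.

\begin{proposition}\label{prop:ext}
Let $(\alpha,\beta)$ be a system of weights for $\varphi$. There are an extension $h$ of $\varphi$, locally bi-Lipschitz in $\dd$ with $h(0)=0$, and a partition of $\dd$ into Borel sets $U_0$ and $U_{I,J}$, $I\sim J$, with the following properties. Almost everywhere in $U_0$ we have $|Dh|+|(Dh)^{-1}|\le C$. For almost every $z\in U_{I,J}$,
\begin{gather}
|z-E(x_I)|\le C|I|,\qquad|h(z)-E(x_J)|\le C|J|,\label{eq:loc}\\
|Dh(z)|\le\frac{C|J|}{\alpha(I,J)|I|},\qquad|(Dh(z))^{-1}|\le\frac{C|I|}{\beta(I,J)|J|},\label{eq:der}\\
K_h(z)=K_{h^{-1}}(h(z))\le\frac C{\alpha(I,J)\beta(I,J)}.\label{eq:K}
\end{gather}
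Furthermore,
\begin{equation}\label{eq:int}
\int_{U_{I,J}}K_h\le\frac{C|I|^2}{\beta(I,J)},\qquad
\int_{h(U_{I,J})}K_{h^{-1}}\le\frac{C|J|^2}{\alpha(I,J)} .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The space of intervals.}
Let $X$ be the inverse of $x\mapsto(x+f(x))/2$, and let $Y=f\circ X$. These are increasing homeomorphisms of $\R$ that commute with translation by $1$, and $X(s)+Y(s)=2s$. So both are Lipschitz, with $X',Y'\ge0$ and $X'+Y'=2$ almost everywhere. On the closure of $\Sigma=\{(s,t):s<t\}$ define
\[
\zeta=\tfrac{1-i}2X(s)+\tfrac{1+i}2X(t),\qquad\omega=\tfrac{1-i}2Y(s)+\tfrac{1+i}2Y(t),
\]
and put $u=\im\zeta$, $v=\im\omega$. Thus $\re\zeta$ and $u$ are the midpoint and the half-length of $[X(s),X(t)]$, and $\omega$ describes the image of this interval under $f$. Both $\zeta$ and $\omega$ are homeomorphisms of $\overline\Sigma$ onto $\overline\hh$, and $|\omega-\zeta|\le3$.

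The conditions $t-s<1$, $u<\frac12$ and $v<\frac12$ are equivalent. Hence $\Sigma$ is partitioned into $\Sigma_0=\{t-s\ge1\}$ and the sets
\[
\Sigma_{I,J}=\big\{\re\zeta\in I+\Z,\ 4|I|\le u<8|I|,\ \re\omega\in J+\Z,\ 4|J|\le v<8|J|\big\}.
\]
The set $\Sigma_{I,J}$ is nonempty exactly when $I\sim J$.

\smallskip
\emph{Step 2. A perturbation of $\zeta$.}
Fix a smooth $\chi\colon\mathbb C\to[0,1]$ that equals $1$ on $[-\frac12,\frac12]\times[4,8]$ and is supported in $[-1,1]\times[2,9]$. Fix a smooth $\chi_0\colon\R\to[0,1]$ that equals $0$ on $(-\infty,\frac14]$ and $1$ on $[\frac12,\infty)$. With a small absolute constant $\epsilon>0$, define on $\Sigma$
\[
P=\zeta+\epsilon\chi_0(u)(\omega-\zeta)+\epsilon\sum_{I\in\D}\ \sum_{m\in x_I+\Z}|I|\,\chi\Big(\frac{\zeta-m}{|I|}\Big)\sum_{J:\,I\sim J}\alpha(I,J)R_{m,J},
\]
where
\[
R_{m,J}=\frac{\omega-f(m)}{\max\{v,8|J|\}} .
\]
The sum is locally finite. So $P$ is locally Lipschitz, and $P(s+1,t+1)=P(s,t)+1$.

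Call $(I,m)$ \emph{active} at a point if $(\zeta-m)/|I|$ lies in the support of $\chi$. At most nine pairs are active at any point. For an active pair we have $2|I|\le u$ and $m\in[X(s),X(t)]$. Therefore $f(m)\in[Y(s),Y(t)]$, which means that
\[
\tau:=\frac{\re\omega-f(m)}v\in[-1,1].
\]
In particular $|R_{m,J}|\le\sqrt2$. Since $\sum_J\alpha(I,J)\le1$, for small $\epsilon$ we get
\begin{equation}\label{eq:close}
|P-\zeta|\le\tfrac12\min\{u,1\}.
\end{equation}

Each level set of $v$ is a null set. Where $v>8|J|$ we have $R_{m,J}=\tau+i$. So almost everywhere $\partial_sR_{m,J}=Y'(s)\overline{\rho_1}$ and $\partial_tR_{m,J}=Y'(t)\rho_2$, where
\[
\rho_1=\rho_2=\frac{1+i}{16|J|}\ \text{ if }v<8|J|,\qquad
\rho_1=\frac{1+\tau}{2v},\ \ \rho_2=\frac{1-\tau}{2v}\ \text{ if }v>8|J|.
\]
For an active pair, the real and imaginary parts of $\rho_1$ and $\rho_2$ lie in $[0,1/v]$. Differentiating $P$ gives
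\begin{align*}
\overline{P_s}&=X'(s)\big(\tfrac{1+i}2+\epsilon Z_1\big)+\epsilon Y'(s)V_1,\\
P_t&=X'(t)\big(\tfrac{1+i}2+\epsilon Z_2\big)+\epsilon Y'(t)V_2 .
\end{align*}
Here $Z_j$ collects the terms of the perturbation in which the derivative falls on $\zeta$ or $u$, so $|Z_j|\le C$. The remaining terms form
\[
V_j=\chi_0(u)\tfrac{1+i}2+\sum_{I,m}|I|\,\chi\Big(\frac{\zeta-m}{|I|}\Big)\sum_{J:\,I\sim J}\alpha(I,J)\rho_j .
\]
Fix $\epsilon$ so that \eqref{eq:close} holds and $\epsilon|Z_j|\le\frac14$. The real and imaginary parts of $\frac{1+i}2+\epsilon Z_j$ then lie in $[\frac14,\frac34]$.

All terms of $V_j$ lie in the closed first quadrant, so they do not cancel. On $\Sigma_0$ we have $\chi_0(u)=1$ and $v\ge\frac12$, and hence $\frac12\le\re V_j,\im V_j\le C$. On $\Sigma_{I,J}$ we claim that
\[
\frac{\alpha(I,J)|I|}{16|J|}\le\re V_j,\ \im V_j\le\frac{C|I|}{|J|}.
\]
For the lower bound keep only the term with this $I$, this $J$ and $|\re\zeta-m|\le|I|/2$. In that term $\chi=1$ and $v<8|J|$. For the upper bound, each active pair contributes at most $u/v$, and $\chi_0(u)\le2u/v$ because $v<\frac12$. Finally $u/v\le2|I|/|J|$.

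We record these estimates in matrix form. On $\Sigma_{I,J}$ let
\[
\lambda(\sigma)=\frac{X'(\sigma)}{|I|}+\frac{Y'(\sigma)}{|J|}\ge2,\qquad\Lambda=\operatorname{diag}\big(\lambda(s),\lambda(t)\big).
\]
Since $\alpha\le1$, almost everywhere on $\Sigma_{I,J}$
\begin{equation}\label{eq:DP}
DP=|I|\,M\Lambda,\qquad M=\begin{pmatrix}\mu_1&\mu_2\\-\mu_3&\mu_4\end{pmatrix},\qquad c\,\alpha(I,J)\le\mu_j\le C .
\end{equation}
On $\Sigma_0$ we have $DP=M$, with $M$ of the same form and $c\le\mu_j\le C$.

\smallskip
\emph{Step 3. $P$ is a homeomorphism.}
A compact subset of $\Sigma$ meets only finitely many sets $\Sigma_{I,J}$. So $\re P_s$, $\re P_t$, $-\im P_s$ and $\im P_t$ have locally uniform positive lower bounds almost everywhere. These bounds integrate along almost every axis-parallel segment in $\Sigma$, and by continuity along every one.

Take distinct points $(s,t),(s',t')\in\Sigma$ with $t\le t'$. Join them by the two segments through $(s,t')$, which lie in $\Sigma$. If $s\le s'$, then $\re P$ increases strictly along this path. If $s\ge s'$, then $\im P$ does. So $P$ is injective. The same argument in a small square shows that $P$ is locally bi-Lipschitz.

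By \eqref{eq:close}, $P$ maps $\Sigma$ into $\hh$, and $P(s,s)=X(s)$ extends it to a proper continuous injection $\overline\Sigma\to\overline\hh$. Thus $P(\Sigma)$ is closed in $\hh$. It is open by invariance of domain. Hence $P$ is a homeomorphism of $\overline\Sigma$ onto $\overline\hh$.

\smallskip
\emph{Step 4. The extension to the half-plane.}
The setting of Step 1 is symmetric under the exchange of $f,X,\zeta,I$ with $f^{-1},Y,\omega,J$. Steps 2 and 3, with $\beta$ in place of $\alpha$, therefore give a homeomorphism $Q\colon\overline\Sigma\to\overline\hh$ which is locally bi-Lipschitz in $\Sigma$ and satisfies $|Q-\omega|\le\frac12\min\{v,1\}$. On $\Sigma_{I,J}$ we have $DQ=|J|\widetilde M\Lambda$ \emph{with the same} $\Lambda$, where $\widetilde M$ is as in \eqref{eq:DP} with $\beta$ for $\alpha$. Set
\[
H=Q\circ P^{-1}.
\]
Then $H$ is a homeomorphism of $\overline\hh$, locally bi-Lipschitz in $\hh$. It satisfies $H=f$ on $\R$, $H(z+1)=H(z)+1$ and $|H(z)-z|\le4$.

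Abbreviate $\alpha=\alpha(I,J)$ and $\beta=\beta(I,J)$. On $\Sigma_{I,J}$,
\[
\det M=\mu_1\mu_4+\mu_2\mu_3\ge c\,\alpha\max_j\mu_j,
\qquad\text{so}\qquad|M^{-1}|=\frac{|M|}{\det M}\le\frac C\alpha .
\]
Likewise $\det\widetilde M>0$ and $|\widetilde M^{-1}|\le C/\beta$. The factor $\Lambda$ cancels in the chain rule:
\[
DH\circ P=\frac{|J|}{|I|}\,\widetilde MM^{-1}.
\]
This gives \eqref{eq:der} for $H$ on $P(\Sigma_{I,J})$. It also gives \eqref{eq:K}, because $K_H=|DH|\,|(DH)^{-1}|$. In the same way $|DH|+|(DH)^{-1}|\le C$ on $P(\Sigma_0)$.

For the integral estimate we use the sharper bound $K_H\circ P\le C/(\beta\det M)$. On one period $\Sigma'=\Sigma_{I,J}\cap\{\re\zeta\in I\}$ it yields
\begin{align*}
\int_{P(\Sigma')}K_H&=\int_{\Sigma'}(K_H\circ P)\,|I|^2\det M\,\lambda(s)\lambda(t)\,ds\,dt\\
&\le\frac{C|I|^2}\beta\int_{\Sigma'}\lambda(s)\lambda(t)\,ds\,dt .
\end{align*}
If $(s,t)\in\Sigma'$, then $x_I\in[X(s),X(t)]$. So both $s$ and $t$ belong to the interval
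\[
W=\big\{\sigma:\ |X(\sigma)-x_I|\le16|I|,\ |Y(\sigma)-f(x_I)|\le16|J|\big\}.
\]
Since $\int_W\lambda\le64$, we obtain $\int_{P(\Sigma')}K_H\le C|I|^2/\beta$. The estimate for $H^{-1}$ is symmetric.

\smallskip
\emph{Step 5. The disk.}
Define $h$ by $h\circ E=E\circ H$ and $h(0)=0$. Put $U_{I,J}=E(P(\Sigma_{I,J}))$ and $U_0=\{0\}\cup E(P(\Sigma_0))$. The map $E$ is locally conformal, $|E'|\le2\pi$ on $\overline\hh$, and $e^{-8\pi}\le|E'(H(z))/E'(z)|\le e^{8\pi}$. So all estimates of Step 4 pass to $h$. The bounds \eqref{eq:loc} follow from \eqref{eq:close} and its analogue for $Q$. The sets $U_0$ and $h(U_0)$ are neighborhoods of the origin, so $h$ is bi-Lipschitz near $0$ as well.
\end{proof}

\section{Sobolev and distortion estimates}

In this section we exhibit one system of weights that serves all exponents. For $I\sim J$ define integers $d(I,J),d^*(I,J)\ge0$ by
\[
\max\{|I'|:I'\sim J\}=2^{d(I,J)}|I|,\qquad\max\{|J'|:I\sim J'\}=2^{d^*(I,J)}|J|,
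\]
and set
\[
\alpha_0=\frac1{2N(I)}+\frac1{72(1+d^*(I,J))^2},\qquad
\beta_0=\frac1{2N^*(J)}+\frac1{72(1+d(I,J))^2}.
\]
For fixed $I$ each value of $d^*$ occurs at most $18$ times, and the same holds for $d$ when $J$ is fixed. So $(\alpha_0,\beta_0)$ is a system of weights.

\begin{proposition}\label{prop:est}
Let $(\alpha,\beta)$ be a system of weights with $\alpha\ge\alpha_0/4$ and $\beta\ge\beta_0/4$, and let $h$ be given by Proposition~\ref{prop:ext}. Then $h$ has property {\rm(v)} of Theorem~\ref{thm:main}, and
\[
\int_\dd K_h^r\le C_r(1+S_r),\qquad1\le r<\infty .
\]
The corresponding statements hold for $h^{-1}$ and $\varphi^{-1}$.
\end{proposition}

\begin{proof}
By symmetry it suffices to treat $h$. By \eqref{eq:incl} we have $2^{d^*}|J|\le|\varphi(17I)|$. So \eqref{eq:der} gives, almost everywhere on $U_{I,J}$,
\[
|Dh|\le C(1+d^*)^2\,2^{-d^*}\frac{|\varphi(17I)|}{|I|}\le C\,\frac{|\varphi(17I)|}{|I|}.
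\]
By \eqref{eq:loc}, the set $\bigcup_JU_{I,J}$ has area at most $C|I|^2$. Property (v) now follows from Lemma~\ref{lem:douglas}.

For the distortion, \eqref{eq:K} and \eqref{eq:int} give
\[
\int_{U_{I,J}}K_h^r\le\frac{C_r|I|^2}{\alpha^{r-1}\beta^r}\le C_r|I|^2N(I)^{r-1}\big(1+d(I,J)\big)^{2r}.
\]
Let $\mathcal P_d$ be the set of pairs $(I,I')\in\D\times\D$ with $|I'|=2^d|I|$ and $17I\cap17I'\ne\emptyset$. If $d(I,J)=d$, then $I'\sim J$ for some $I'$ of length $2^d|I|$. Both $17I$ and $17I'$ contain $\varphi^{-1}(J)$, so $(I,I')\in\mathcal P_d$. Consequently
\[
\int_{\dd\setminus U_0}K_h^r\le C_r\sum_{d\ge0}(1+d)^{2r}\sum_{(I,I')\in\mathcal P_d}|I|^2N(I)^{r-1}N(I').
\]
Each $I$ occurs in at most $C$ pairs of $\mathcal P_d$, and each $I'$ in at most $C2^d$. By H\"older's inequality the inner sum is at most
\[
\Big(\sum_{\mathcal P_d}|I|^2N(I)^r\Big)^{1-\frac1r}\Big(\sum_{\mathcal P_d}4^{-d}|I'|^2N(I')^r\Big)^{\frac1r}\le C\,2^{-d/r}S_r .
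\]
The series $\sum_d(1+d)^{2r}2^{-d/r}$ converges, and $K_h\le C$ on $U_0$.
\end{proof}

\section{Necessity of the boundary conditions}

In this section $g$ is an arbitrary extension of $\varphi$ with finite distortion and $g(0)=0$. It lifts through $E$ to a homeomorphism $G$ of $\overline\hh$ with $G=f$ on $\R$ and $G(z+1)=G(z)+1$. The distortion of $G$ is $K=K_g\circ E$.

For $I\in\D$ let $B_I=\{z\in\hh:|z-x_I|<16|I|\}$, and let $\langle F\rangle_I$ denote the mean of $F$ over $B_I$. Put $\Omega=(0,1)^2$. If $F\ge0$ is $1$-periodic and $1<p<\infty$, then
\begin{equation}\label{eq:max}
\sum_{I\in\D}|I|^2\langle F\rangle_I^p\le C_p\int_\Omega F^p .
\end{equation}
Indeed, the squares $I\times(|I|,2|I|)\subset B_I$ are disjoint. On each of them, $\langle F\rangle_I$ is at most $C$ times the Hardy--Littlewood maximal function of $F\mathbf 1_{(-1,2)\times(0,1)}$.

\begin{lemma}\label{lem:la}
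For every finitely supported $b\ge0$ there is a $1$-periodic measurable $F\ge0$ on $\hh$ such that
\[
\int_\Omega F^2\le C\sum_Jb_J^2\qquad\text{and}\qquad
\sum_{J:\,I\sim J}b_J\le C|I|\,\big\langle F\sqrt K\big\rangle_I\quad\text{for all }I\in\D .
\]
\end{lemma}

\begin{proof}
Let $\varrho=\sum_J\sum_{n\in\Z}b_J|J|^{-1}\mathbf 1_{B_J+n}$ and $F=(\varrho\circ G)\sqrt{J_G}$. The function $\varrho$ is bounded, $1$-periodic, and zero for $\im z\ge1$. By Cauchy--Schwarz and \eqref{eq:max},
\[
\int_\Omega\varrho^2=\sum_J\frac{b_J}{|J|}\int_{B_J}\varrho\le C\Big(\sum_Jb_J^2\Big)^{1/2}\Big(\int_\Omega\varrho^2\Big)^{1/2}.
\]
So $\int_\Omega\varrho^2\le C\sum b_J^2$. The area inequality for $\W^{1,1}_{\rm loc}$ homeomorphisms, see \cite{HKb}, gives $\int_\Omega F^2\le\int_{G(\Omega)}\varrho^2$. The integer translates of $G(\Omega)$ are disjoint, so the last integral is at most $\int_\Omega\varrho^2$. This proves the first inequality.

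Fix $I$. For $0<\theta<|I|/2$ let $\gamma_\theta^+$ be the upper semicircle from $x_I-\theta$ to $x_I+9|I|+\theta$. Let $\gamma_\theta^-$ be the upper semicircle from $x_I+\theta$ to $x_I-9|I|-\theta$. Each of the two families is concentric and, apart from endpoints, lies in $B_I$.

Suppose $I\sim J$. Then there is an interval $[a_1,a_2]$ with $I\subset[a_1,a_2]\subset[x_I-9|I|,x_I+9|I|]$ whose image under $f$ has length at least $8|J|$ and lies within $9|J|$ of $x_J+n$, for some $n\in\Z$. If $f(a_2)-f(x_I)\ge4|J|$, then $G\circ\gamma_\theta^+$ starts in $[f(a_1),f(x_I)]$ and ends to the right of $f(a_2)$. So it has length at least $4|J|$ inside $B_J+n$. Otherwise $f(x_I)-f(a_1)\ge4|J|$, and the same holds for $G\circ\gamma_\theta^-$.

For almost every $\theta$, the map $G$ is locally absolutely continuous on both open semicircles. Summing over $J$, we obtain
\[
4\sum_{J:\,I\sim J}b_J\le\sum_\pm\int_{G\circ\gamma_\theta^\pm}\varrho\,|dw|\le\sum_\pm\int_{\gamma_\theta^\pm}(\varrho\circ G)|DG|\,|dz| .
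\]
Integrate in $\theta$ using polar coordinates, and note that $(\varrho\circ G)|DG|\le F\sqrt K$.
\end{proof}

\begin{proposition}\label{prop:nec}
Let $g$ be as above.
\begin{enumerate}[\rm(a)]
\item If $K_g\in\LL^r(\dd)$ with $1\le r<\infty$, then $S_r<\infty$.
\item If $K_g\in\LL^2(\dd)$, then $k(I)=C\langle K^2\rangle_I^{1/2}$ is a majorant for $\varphi$.
\item If $g$ is a David map, then $\varphi$ satisfies the linking condition.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $|E'|\ge c$ on $\Omega$, integrability properties of $K_g$ on $\dd$ pass to $K$ on $\Omega$.

(a) Apply Lemma~\ref{lem:la} with $b$ the indicator of $\{J:I\sim J\}$. By Cauchy--Schwarz, $N(I)\le CN(I)^{1/2}\langle K\rangle_I^{1/2}$, so $N(I)\le C\langle K\rangle_I$. For $r>1$ the claim follows from \eqref{eq:max}.

For $r=1$ we use that a planar homeomorphism with integrable distortion has a Sobolev inverse with $\int|Dg^{-1}|^2=\int K_g$, see \cite{HK,HKO}. Thus $\varphi^{-1}$ satisfies the $2$-Douglas condition. For fixed $J$, the arcs $I\sim J$ have length at most $|\varphi^{-1}(17J)|$, and there are at most $18$ of each length. By Lemma~\ref{lem:douglas},
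\[
S_1=\sum_J\sum_{I:\,I\sim J}|I|^2\le C\sum_J|\varphi^{-1}(17J)|^2<\infty .
\]

(b) By H\"older's inequality, $\langle F\sqrt K\rangle_I^2\le\langle F^{4/3}\rangle_I^{3/2}\langle K^2\rangle_I^{1/2}$. Lemma~\ref{lem:la} and \eqref{eq:max} with $p=\frac32$ give
\[
\sum_I\langle K^2\rangle_I^{-1/2}\Big(\sum_{J:\,I\sim J}b_J\Big)^2\le C\sum_I|I|^2\langle F^{4/3}\rangle_I^{3/2}\le C\int_\Omega F^2\le C\sum_Jb_J^2 .
\]

(c) Let $e^{\kappa K_g}\in\LL^1(\dd)$ and put $\Theta=\frac4\kappa\log\frac1{|I|}$. Where $K>\Theta$ we have $K^2\le C_\kappa e^{\kappa K/2}\le C_\kappa|I|^2e^{\kappa K}$. Hence $\langle K^2\rangle_I\le\Theta^2+C_\kappa\int_\Omega e^{\kappa K}$. By (b), a constant multiple of $\log(1/|I|)$ is a majorant.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:qc}]
The first inequality follows from Proposition~\ref{prop:nec}(b). For the second we may assume $\|T_\varphi\|<\infty$. Apply Lemma~\ref{lem:schur} with $k\equiv\|T_\varphi\|^2\ge1$, and then Proposition~\ref{prop:ext}.
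\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The boundary conditions are necessary for an arbitrary extension. In (i) this is the trace theorem, and in (iv) it is the theorem of Beurling and Ahlfors. In (ii) and (iii) we may assume that the extension fixes the origin. Indeed, we can postcompose it with a diffeomorphism of $\overline\dd$ that is the identity near $\Sc$, which changes the distortion by a bounded factor. Propositions~\ref{prop:nec} and~\ref{prop:dyadic} then apply.

To construct $h$, use Lemma~\ref{lem:schur} to choose three systems of weights.
\begin{itemize}
\item If $\varphi$ satisfies the linking condition, take $\alpha_1\beta_1\ge c_\varphi/\log(1/|I|)$.
\item If $\varphi^{-1}$ satisfies the linking condition, apply the lemma to $\varphi^{-1}$ and exchange the roles of the two weights. This gives $\alpha_2\beta_2\ge c_\varphi/\log(1/|J|)$.
\item If $\varphi$ is quasisymmetric, then $\|T_\varphi\|<\infty$ by \cite{BA} and Theorem~\ref{thm:qc}. Take $\alpha_3\beta_3\ge c_\varphi$.
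\end{itemize}
Whenever a hypothesis fails, use $(\alpha_0,\beta_0)$ instead. Let $h$ be the extension that Proposition~\ref{prop:ext} gives for
\[
\alpha=\tfrac14(\alpha_0+\alpha_1+\alpha_2+\alpha_3),\qquad\beta=\tfrac14(\beta_0+\beta_1+\beta_2+\beta_3).
\]
Propositions~\ref{prop:est} and~\ref{prop:dyadic} give (v) and the sufficiency in (i) and (ii), for both $h$ and $h^{-1}$.

Next, $\alpha\beta\ge\alpha_j\beta_j/16$ for each $j$. Suppose $\varphi$ satisfies the linking condition. Then \eqref{eq:K} gives $K_h\le C_\varphi\log(1/|I|)$ on $U_{I,J}$, where $1-|z|\le C|I|$ by \eqref{eq:loc}. Hence
\begin{equation}\label{eq:Klog}
K_h(z)\le C'_\varphi\log\frac e{1-|z|}\qquad\text{almost everywhere in }\dd .
\end{equation}
This makes $e^{\kappa K_h}$ integrable for $\kappa<1/C'_\varphi$, which proves (iii). The second system does the same for $h^{-1}$. Finally, if $\varphi$, or equivalently $\varphi^{-1}$, is quasisymmetric, then the third system and \eqref{eq:K} show that $K_h$ and $K_{h^{-1}}$ are bounded.
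\end{proof}

Theorem~\ref{thm:Lr} follows from Theorem~\ref{thm:main} and Proposition~\ref{prop:dyadic}. In Theorem~\ref{thm:david}, the implication (a)$\Rightarrow$(b) is part of Theorem~\ref{thm:main}. The implications (b)$\Rightarrow$(c)$\Rightarrow$(a) are \eqref{eq:Klog} and the sentence after it.

\section{Failure of integral criteria for David maps, Example~\ref{ex}}

In this section we construct Example~\ref{ex}. Let $\varphi$ and $\psi$ have odd lifts $f_1$ and $f_2$ that are smooth with positive derivative off $\Z$, equal the identity on $[\frac14,\frac34]$, and satisfy
\[
f_1(x)=\exp(-\log^2x),\qquad f_2(x)=\frac1{\log\log(1/x)}\qquad\text{for small }x>0 .
\]

The map $\varphi$ is essentially the one in \cite[Section 6]{KO}. Extend $f_1$ by $z\mapsto f_1(|z|)z/|z|$ in the half-disk $|z|\le\frac14$, periodically in its integer translates, and by the identity elsewhere in $\hh$. The distortion equals $2\log(1/|z|)$ near $0$ and is bounded away from $\Z$. So $\varphi$ has a David extension. For small $x>0$ and $x/2\le t\le x$,
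\[
\delta_\varphi(x,t)\ge\frac{f_1(3x/2)}{f_1(x)}-1\ge x^{-1/2},
\]
because $2\log\frac32>\frac12$. Hence $|\{\delta_\varphi\ge\lambda\}|\ge\lambda^{-4}/4$ for large $\lambda$.

Now consider $\psi$, and let $t$ be small. If $\operatorname{dist}(x,\Z)\ge2t$, then $f_2'$ varies by a bounded factor on $[x-t,x+t]$. If $|x|<2t$, then both increments in $\delta_\psi(x,t)$ lie between $tf_2'(3t)\ge c\log^{-2}(1/t)$ and $1$. It follows that $\delta_\psi(x,t)\le C_\psi\log^2(1/t)$ for all $x$ and all $t\le\frac12$. Therefore
\[
|\{\delta_\psi\ge\lambda\}|\le e^{-c_\psi\sqrt\lambda}\le|\{\delta_\varphi\ge\lambda\}|\qquad\text{for large }\lambda .
\]

It remains to see that $\psi$ violates the linking condition. The arc $A_n=E([-2^{2-n},2^{2-n}])$ has core $[0,2^{-n})$. For large $m$, the core of $\psi(A_n)$ is $J_m=[0,2^{-m})$ whenever
\[
2^{m-3}<\log\big((n-2)\log2\big)\le2^{m-2}.
\]
Test \eqref{eq:link} with $b$ the indicator of the single arc $J_m$. The left side is at least the sum of $1/(n\log2)$ over these $n$, which is at least $c\,2^m$. The right side does not depend on $m$. By Theorem~\ref{thm:david}, $\psi$ has no David extension.

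\end{document}
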